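\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bdim}{\overline{\dim}\,}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\title{Closed invariant sets and Radon invariant measures\\ on amenable covers}
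\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a non-compact simple Lie group and $X$ a regular cover, with amenable deck group, of a finite volume quotient of $G$. For every Zariski dense subgroup $\Gamma\subseteq G$, we show that a closed $\Gamma$-invariant subset of $X$ is either discrete or equal to $X$, and that an ergodic $\Gamma$-invariant Radon measure is proportional to the Haar measure or to the counting measure of a discrete orbit. No recurrence assumption is made. Conversely, this extension of the Benoist--Quint dichotomy to infinite volume fails on every non-amenable regular cover.
\end{abstract}

\section*{Introduction}

This paper concerns the rigidity of group actions on homogeneous spaces of infinite volume. Throughout, $G$ is a connected non-compact real Lie group with finite centre and simple Lie algebra $\g$. A subgroup $\Gamma\subseteq G$ is \emph{Zariski dense} if $\Ad\Gamma$ is Zariski dense in $\Ad G$. Given a discrete subgroup $\Lambda\subseteq G$, one would like to list the closed subsets and the Radon measures of $G/\Lambda$ that $\Gamma$ preserves. In \emph{finite volume}, Y.~Benoist and J.-F.~Quint obtained the answer by classifying the stationary measures of a random walk.

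\begin{theorem*}[Benoist--Quint \cite{BQ}]
Let $\Lambda_0\subseteq G$ be a lattice and $\Gamma\subseteq G$ a Zariski dense subgroup. Every infinite $\Gamma$-invariant subset of $G/\Lambda_0$ is dense, and the Haar measure is the only atom-free $\Gamma$-invariant probability measure.
\end{theorem*}

Much less is known in \emph{infinite volume}. The work of A.~Eskin and E.~Lindenstrauss \cite{EL} allows an arbitrary discrete subgroup, but deals with finite measures. For infinite measures, our starting point is the following result.

\begin{theorem*}[B\'enard \cite{Ben1}]
Let $\mu$ be a finitely supported probability measure generating a strongly irreducible semigroup $\Gamma\subseteq SL_d(\Z)$, and let $\chi:\Gamma\to\R$ be a morphism of zero $\mu$-mean. For the action $g(x,t)=(gx,t+\chi(g))$ on $\T^d\times\R$, the ergodic $\mu$-stationary Radon measures are invariant and homogeneous.
\end{theorem*}

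Here the motion in the non-compact direction does not depend on the point of the torus, and the proof uses the recurrence of this motion. Both features are lost on a general \emph{regular cover}
\[
X=G/\Lambda\longrightarrow X_0=G/\Lambda_0,
\]
where $\Lambda$ is a normal subgroup of a lattice $\Lambda_0$. We call $D=\Lambda_0/\Lambda$ the deck group. For $D=\Z^k$, the recurrence, ergodicity and drift of random walks on $X$ were studied by J.-P.~Conze and Y.~Guivarc'h \cite{CG} and by T.~B\'enard \cite{Ben2}. Unipotent flows suggest that rigidity could fail. Already on $\Z$-covers of compact hyperbolic surfaces, the horocycle flow has non-homogeneous ergodic Radon measures \cite{BL,Sar} and fractal orbit closures \cite{FLM}.

We determine exactly the regular covers on which the Benoist--Quint dichotomy survives. A subset of $X$ is called \emph{discrete} if it meets every compact set in a finite set.

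\begin{thmA}
Let $\Lambda_0\subseteq G$ be a lattice, $\Lambda$ a normal subgroup of $\Lambda_0$, and $X=G/\Lambda$. The following are equivalent.
\begin{enumerate}
\item[(i)] The group $\Lambda_0/\Lambda$ is amenable.
\item[(ii)] For every Zariski dense subgroup $\Gamma\subseteq G$, every closed $\Gamma$-invariant subset of $X$ is discrete or equal to $X$.
\item[(iii)] For every Zariski dense subgroup $\Gamma\subseteq G$, every atom-free $\Gamma$-invariant Radon measure on $X$ is a multiple of the Haar measure.
\end{enumerate}
\end{thmA}

The lattice need not be cocompact or arithmetic, and no growth condition is imposed on the measures. Infinite amenable covers exist when $G$ is locally isomorphic to $SO(n,1)$ or $SU(n,1)$, and every finitely generated amenable group occurs as a deck group for $G=SL_2(\R)$. When $\Gamma$ is itself a lattice, the conclusions follow from \cite{BQ} by exchanging the roles of $\Gamma$ and $\Lambda$; see also the appendix of \cite{Pan}. The point of Theorem A is that both groups may have infinite covolume.

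For arithmetic lattices we also identify the discrete orbits. For instance, let $\Lambda$ be any term of the derived series of $SL_2(\Z)$, and let $\Gamma\subseteq SL_2(\R)$ be finitely generated and Zariski dense. Then $\Gamma\Lambda$ is dense in $SL_2(\R)$, unless $\Gamma\cap SL_2(\Z)$ has finite index in $\Gamma$.

Unlike \cite{Ben1}, we work with groups rather than semigroups, and we do not classify the stationary measures that are not invariant. For the walk given by the heat kernel, such measures do exist on some solvable covers, since these carry non-constant positive harmonic functions \cite{LS}.

\medskip

A random walk on $X$ is in general transient. Our substitute for recurrence is a \emph{confinement theorem}: from \emph{every} starting point, the probability of remaining in a large compact set decays at an arbitrarily small exponential rate. On average over the starting point, this is the easy half of Kesten's criterion \cite{Kes}. The difficulty is to reach every point, because the sets and measures to be excluded are singular. The deep external input is the effective equidistribution theorem of T.~B\'enard and W.~He \cite{BH}, which is only applied on $X_0$. The text is organized as follows.

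\medskip

\emph{Section 1}: We give detailed statements, recall the results that we use, and show that amenability is necessary.

\emph{Section 2}: We prove three estimates valid on any cover. The last one says that a measure of positive dimension is smoothed by the walk.

\emph{Section 3}: We study \emph{traps}, which are the bounded sets that the walk leaves slowly. A compact trap of zero volume has small dimension.

\emph{Section 4}: We construct a trap with non-empty interior. This is the heart of the proof.

\emph{Section 5}: We deduce the confinement theorem and the ergodicity of the Haar measure.

\emph{Section 6}: We classify closed invariant sets and invariant Radon measures.

\emph{Appendix A}: We treat the discrete orbits when $\Lambda_0$ is arithmetic.

\section{First considerations}

We state a more precise form of Theorem A and explain the role of amenability.

\medskip

\noindent\textbf{Notations.} Let $\pi:X\to X_0$ be the covering map. The group $D$ acts freely on $X$ on the right and commutes with $G$. Let $m_0$ be the Haar probability measure on $X_0$ and $m$ its lift to $X$. For $f:X\to[0,\infty)$ and $y\in X_0$, put
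\[
\bar f(y)=\Big(\sum_{\pi(x)=y}f(x)^2\Big)^{1/2},\qquad\text{so that}\quad \|\bar f\|_{L^2(m_0)}=\|f\|_{L^2(m)} .
\]

We fix a right invariant Riemannian metric on $G$ and denote by $d$ the quotient distances on $X$ and $X_0$. The group $D$ acts by isometries, and $g\in G$ acts by an $\|\Ad g\|$-Lipschitz map. Balls $B(x,r)$ are open, and $E^{(t)}=\{x: d(x,E)<t\}$. The upper box dimension of a compact set $E$ is denoted by $\bdim E$.

Every Zariski dense subgroup contains a finitely generated one \cite[\S 8]{BQ}. Hence, to prove that (i) implies (ii) and (iii), we may assume that \emph{$\Gamma$ is finitely generated}. We fix a \emph{symmetric} probability measure $\mu$ whose support is finite, generates $\Gamma$, and contains the identity $\id$. We write $\mu^n$ for its convolution powers and set
\[
Pf(x)=\int f(gx)\,d\mu(g),\qquad P^n(x,E)=\mu^n\{g: gx\in E\}.
\]
For a compact set $K$, let $P^n_K(x,E)$ be the probability that the trajectory $x_0=x,x_1,\dots,x_n$ of the walk stays in $K$ and ends in $E$. We fix $L\geq1$ such that $\|\Ad g\|\leq e^L$ on $\supp\mu$.

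\subsection{Detailed statements}

\begin{theorem}\label{main}
Assume that $D$ is amenable.
\begin{enumerate}
\item[(a)] Every closed $\Gamma$-invariant subset of $X$ is discrete or equal to $X$.
\item[(b)] Every atom-free $\Gamma$-invariant Radon measure on $X$ is a multiple of $m$. Consequently, an ergodic invariant Radon measure is a multiple of $m$ or of the counting measure of a discrete orbit.
\item[(c)] For each $x\in X$, there are two cases. Either $\Gamma x$ is dense, and then $P^n(x,U)^{1/n}\to1$ for every non-empty open set $U$. Or $\Gamma x$ is discrete, and then it carries a $\Gamma$-invariant mean.
\item[(d)] If $\Lambda_0$ is arithmetic, then $\Gamma x$ is discrete if and only if $\Gamma\pi(x)$ is finite.
\end{enumerate}
\end{theorem}

We do not settle whether (d) holds for non-arithmetic lattices. The theorem will be deduced from a property of the walk, which we now formulate.

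\begin{definition}
Let $\theta\in(0,1)$. A bounded Borel set $A\subseteq X$ is a \emph{$\theta$-trap} if there is $c>0$ such that $P^n(x,A)\geq c\,\theta^n$ for all $x\in A$ and all $n\geq0$.
\end{definition}

\begin{theorem}[Confinement]\label{conf}
Assume that $D$ is amenable. For every $\theta\in(0,1)$, every compact subset of $X$ is contained in a compact $\theta$-trap.
\end{theorem}

\subsection{Reminders}

Besides the theorem of Benoist--Quint quoted above, we use the following three results.

\medskip

\noindent\textbf{Spectral gap} (\cite{Bek} and \cite[Theorem C]{Sha}). There is $\rho\in[\frac12,1)$ such that
\begin{equation}\label{gap}
\|Pf\|_2\leq\rho\|f\|_2\qquad\text{for all }f\in L^2(m_0)\text{ with }m_0(f)=0 .
\end{equation}
We set $\sigma=|\log\rho|/L\in(0,1)$.

\medskip

\noindent\textbf{Expansion} (\cite[Lemma 4.2]{EM}, iterated). There are $s,\tau\in(0,1]$ and $C\geq1$ such that
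\begin{equation}\label{exp}
\int\|\Ad(g)v\|^{-s}\,d\mu^n(g)\leq Ce^{-\tau n}\|v\|^{-s}\qquad\text{for all }v\in\g\setminus\{0\},\ n\geq0 .
\end{equation}

\begin{theorem}[B\'enard--He {\cite[Theorem 1.2]{BH}}]\label{BH}
For every $\kappa\in(0,1]$ there is $\eps>0$ such that the following holds for all small enough $r>0$. Let $\nu$ be a probability measure on $X_0$ such that $\nu(B(y,u))\leq u^\kappa$ for all $y\in X_0$ and $u\in[r,r^\eps]$. Then, for every $n\geq|\log r|$ and every bounded Lipschitz function $f$ on $X_0$,
\[
|\nu(P^nf)-m_0(f)|\leq\big(r^\eps+2\nu\{\mathrm{inj}\leq r^\eps\}\big)\big(\|f\|_\infty+\mathrm{Lip}(f)\big),
\]
where $\mathrm{inj}$ denotes the injectivity radius.
\end{theorem}

This theorem holds for every lattice and involves no arithmetic assumption on $\mu$.

\subsection{Necessity of amenability}

The next proposition shows that each of (ii) and (iii) implies (i) in Theorem A.

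\begin{prop}\label{converse}
If $D$ is not amenable, there are a Zariski dense subgroup $\Gamma'\subseteq G$ and a closed $\Gamma'$-invariant set $F\neq X$ with $m(F)>0$. Thus $F$ contradicts (ii) and $m_{|F}$ contradicts (iii).
\end{prop}

\begin{proof}
We first check that the representation of $G$ on $L^2(m)$ has no almost invariant vectors. Suppose that $(f_j)$ is an almost invariant sequence of unit vectors; we may take $f_j\geq0$. The functions $\bar f_j$ are also almost invariant, so $\bar f_j\to1$ in $L^2(m_0)$ by \eqref{gap}. Let $Q$ be a compact neighbourhood of $\id$ that embeds in $X_0$, and let $|Q|$ be its Haar measure. For $u\in D\subseteq X$, put $v_j(u)=\int_Qf_j^2(qu)\,dq$. Then $\sum_uv_j(u)\to|Q|$. For $\lambda\in\Lambda_0$, the substitution $g=q\lambda q'^{-1}$ gives
\begin{align*}
\sum_{u}|v_j(\lambda u)-v_j(u)|&\leq\frac1{|Q|}\int_Q\int_Q\sum_u|f_j^2(q\lambda u)-f_j^2(q'u)|\,dq\,dq'\\
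&\leq\frac1{|Q|}\int_{Q\lambda Q^{-1}}\|f_j^2(g\,\cdot)-f_j^2\|_{L^1(m)}\,dg\longrightarrow0 .
\end{align*}
This is Reiter's condition for $D$, a contradiction.

Let $V\subseteq X$ be a non-empty bounded open set, invariant under a maximal compact subgroup of $G$. In the absence of almost invariant vectors, matrix coefficients decay polynomially \cite{Cow,CHH}: there are $C',\zeta>0$ such that $m(gV\cap V)\leq C'\|\Ad g\|^{-\zeta}$ for all $g\in G$. For every $R>1$, there is a Zariski dense free (Schottky) subgroup $\Gamma'$ on two generators such that $\|\Ad\gamma\|\geq R^{|\gamma|}$, where $|\gamma|$ is the word length \cite{Tits,Beno}. For large $R$ we obtain $\sum_{\gamma\neq\id}m(\gamma V\cap V)\leq m(V)/2$. Choose a non-empty open set $U\subseteq V$ with $m(U)<m(V)/2$. Then $F=X\setminus\Gamma'U$ meets $V$ in a set of positive measure.
\end{proof}

\section{Separation and smoothing}

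We transfer the three results recalled above to the cover $X$. Amenability plays no role in this section.

\begin{lemma}[Small sets]\label{small}
For every Borel set $V\subseteq X$, every non-negative $f\in L^2(m)$ and every $n\geq0$,
\[
\|1_VP^nf\|_2\leq\big(\rho^n+m(V)^{1/2}\big)\|f\|_2 .
\]
\end{lemma}

\begin{proof}
We push functions down to $X_0$, as in \cite{BMP}. An element $g$ maps the fibre over $y$ bijectively onto the fibre over $gy$. Minkowski's inequality therefore gives $\overline{1_VP^nf}\leq1_{\pi(V)}P^n\bar f$. Write $\bar f$ as a constant plus a function of zero mean, then use \eqref{gap} and $m_0(\pi(V))\leq m(V)$.
\end{proof}

\begin{lemma}[Close pairs]\label{pairs}
There is $C_0\geq1$ with the following property. For every compact subset $K$ of $X$ or of $X_0$, there is $r_K\in(0,1]$ such that, whenever $n\geq0$, $x\in K$ and $0<d(x,y)\leq r_Ke^{-Ln}$,
\begin{equation}\label{pair1}
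\int1_K(gx)\,d(gx,gy)^{-s}\,d\mu^n(g)\leq C_0e^{-\tau n}d(x,y)^{-s},
\end{equation}
\begin{equation}\label{pair2}
\mu^n\{g: gx\in K,\ d(gx,gy)\leq3d(x,y)\}\leq3C_0e^{-\tau n}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $r_K$ so small that, for $z\in K$ and $\|v\|\leq2r_K$, we have $\frac12\|v\|\leq d(z,\exp(v)z)\leq2\|v\|$, and so that these points $\exp(v)z$ cover the closed ball of radius $r_K$ around $z$. Write $y=\exp(v)x$ with $\|v\|\leq2d(x,y)$. Then $gy=\exp(\Ad(g)v)gx$ and $\|\Ad(g)v\|\leq2r_K$ for $g\in\supp\mu^n$. Hence \eqref{pair1} follows from \eqref{exp}, with $C_0=4C$. Markov's inequality gives \eqref{pair2}.
\end{proof}

In the next lemma, it is essential that $a$ and $\eps$ do not depend on $K$. The use of \eqref{pair1} to propagate non-concentration comes from \cite{BQ,BH0}.

\begin{lemma}[Smoothing]\label{smooth}
There is $a\geq1$, and for every $\kappa\in(0,1]$ there is $\eps=\eps(\kappa)\in(0,1]$, such that the following holds for every compact set $K\subseteq X$ and every $r>0$ small enough in terms of $K$ and $\kappa$. Let $\nu$ be a probability measure on $X$ giving mass at most $r^\kappa$ to every ball of radius $r$. Then, for every $n\geq a|\log r|$, every Borel set $E\subseteq X$ and every $t\in(0,1]$,
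\[
\int P^n_K(x,E)\,d\nu(x)\leq m(E^{(t)})+\frac{2r^\eps}{t}.
\]
\end{lemma}

\begin{proof}
Fix an integer $q\geq1$ with $C_0e^{-\tau q}\leq\frac12$, and put $a=2q+1$. The symbol $C_K$ denotes constants that depend on $K$ but not on $r$ or $\nu$. Let $K_0=\pi(K)$. For $x\in K_0$ and $y\in X_0\setminus\{x\}$, we have
\[
\int1_{K_0}(gx)\,d(gx,gy)^{-s}\,d\mu^q(g)\leq\tfrac12d(x,y)^{-s}+C_K .
\]
Indeed, either \eqref{pair1} applies, or $d(gx,gy)\geq r_{K_0}e^{-2Lq}$ for all $g\in\supp\mu^q$.

Iterate this inequality $j=\lceil\log_2(1/r)\rceil$ times, and put $n_0=jq\leq2q|\log r|$. If $x,y\in K$ satisfy $d(\pi x,\pi y)\geq r$, and their trajectories $(x_i)$, $(y_i)$ are driven by the same increments, we obtain
\begin{equation}\label{moment}
\mathbb E\big[d(\pi x_{n_0},\pi y_{n_0})^{-s}\,1_{\{x_0,\dots,x_{n_0}\in K\}}\big]\leq 2^{-j}r^{-s}+2C_K\leq1+2C_K .
\end{equation}
The remaining pairs in $K\times K$ have $\nu\otimes\nu$-measure at most $C_Kr^\kappa$, because the number of points of a fibre of $\pi$ that lie in $K^{(1)}$ is bounded.

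Let $\nu_0$ be the image under $\pi$ of $\int P^{n_0}_K(x,\cdot)\,d\nu(x)$. Apply the Cauchy--Schwarz inequality with respect to the increments, and then \eqref{moment}. This gives
\[
\nu_0(B(z,u))^2\leq C_K(r^\kappa+u^s)\qquad(z\in X_0,\ u>0).
\]
Complete $\nu_0$ into a probability measure $\nu_1\geq\nu_0$ by adding a multiple of the restriction of $m_0$ to a fixed ball. With $\kappa'=\min(\kappa,s)/4$, we have $\nu_1(B(z,u))\leq C_Ku^{2\kappa'}$ for $u\in[r,1]$. Let $\eps$ be given by Theorem \ref{BH} for $\kappa'$. For small $r$, that theorem applies to $\nu_1$. Its injectivity term vanishes, since $\nu_1$ is carried by a compact set that depends only on $K$.

Take $f=\max(0,1-d(\cdot,\pi E)/t)$. Then $m_0(f)\leq m(E^{(t)})$ and $\|f\|_\infty+\mathrm{Lip}(f)\leq2/t$. As $n-n_0\geq|\log r|$,
\[
\int P^n_K(x,E)\,d\nu(x)\leq\nu_1(P^{n-n_0}f)\leq m(E^{(t)})+2r^\eps/t .
\]
This conclusion remains true if $\eps$ is decreased.
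\end{proof}

\section{Traps}

We record how traps can be combined and produced. We then show that a compact trap has either positive volume or small dimension.

\subsection{Elementary properties}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(1)] Let $A$ be a bounded Borel set and $M\geq1$. If for every $x\in A$ there is $n\in[1,M]$ with $P^n(x,A)\geq\theta^n$, then $A$ is a $\theta$-trap.
\item[(2)] The class of $\theta$-traps is stable under finite unions, closure, translation by $D$, intersection with a $\Gamma$-invariant Borel set, and the operations $A\mapsto A\cup g^{-1}A$ for $g\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $x\in A$, we claim that $P^n(x,A)\geq\mu(\id)^M\theta^n$. For $n\leq M$ this holds because the walk can stay put. For $n>M$ it follows by induction from the Markov property.

(2) For the closure, note that $x\mapsto P^n(x,\overline A)$ is upper semicontinuous. For the last operation, choose $\ell$ with $\mu^\ell(g)>0$. If $x\in g^{-1}A$ and $n\geq\ell$, then $P^n(x,A)\geq\mu^\ell(g)\,c\,\theta^{n-\ell}$. For $n<\ell$ the walk can stay put. The other assertions are immediate.
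\end{proof}

Conversely, if $A$ is a $\theta'$-trap with $\theta'>\theta$, then $\theta^{-N}\inf_{x\in A}P^N(x,A)\to\infty$. We use this without further comment.

The next lemma is a measured form of the classical fact that a finite graph has a subgraph whose minimal degree is at least half the average degree.

\begin{lemma}[Pruning]\label{core}
Let $\nu$ be a $\Gamma$-invariant Radon measure on $X$, let $N\geq1$ and $\beta>0$, and put $\cE(E)=\int_EP^N(x,E)\,d\nu(x)$. If $E$ is compact and $\cE(E)>2\beta\nu(E)$, then $E$ contains a compact set $E_*$ such that $\nu(E_*)>0$ and $P^N(x,E_*)\geq\beta$ for all $x\in E_*$.
\end{lemma}

\begin{proof}
Put $E_0=E$ and $E_{j+1}=\{x\in E_j:P^N(x,E_j)\geq\beta\}$. These sets are compact. Their intersection $E_*$ satisfies $P^N(x,E_*)\geq\beta$ for all $x\in E_*$. Since $P$ is self-adjoint on $L^2(\nu)$,
\[
\cE(E_j)-\cE(E_{j+1})\leq2\int_{E_j\setminus E_{j+1}}P^N(x,E_j)\,d\nu(x)\leq2\beta\,\nu(E_j\setminus E_{j+1}).
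\]
Summing over $j$ gives $\cE(E_*)\geq\cE(E)-2\beta\nu(E)>0$.
\end{proof}

Amenability enters the proof only through the following lemma.

\begin{lemma}\label{folner}
Assume that $D$ is amenable. Let $\nu$ be the lift to $X$ of a $\Gamma$-invariant probability measure on $X_0$. For every $N\geq1$, there is a compact set $E_*$ such that $\nu(E_*)>0$ and $P^N(x,E_*)\geq\frac13$ for all $x\in E_*$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a Borel fundamental domain for $D$. For $x\in\Omega$, define $c(g,x)\in D$ by $gx\in\Omega\,c(g,x)$. For a finite set $\Phi\subseteq D$,
\[
\frac{\cE(\Omega\Phi)}{\nu(\Omega\Phi)}=\int\int_\Omega\frac{|\Phi\cap c(g,x)^{-1}\Phi|}{|\Phi|}\,d\nu(x)\,d\mu^N(g).
\]
By dominated convergence, this ratio tends to $1$ along a F\o lner sequence. By inner regularity, some compact set $E$ satisfies $\cE(E)>\frac23\nu(E)$. Now apply Lemma \ref{core}.
\end{proof}

\subsection{Traps of zero volume}

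\begin{prop}[Dimension gap]\label{dimgap}
For every $\kappa\in(0,1]$ there is $\theta_\kappa<1$ with the following property. If $\theta>\theta_\kappa$ and $A$ is a compact $\theta$-trap with $m(A)=0$, then $\bdim A\leq\kappa$.
\end{prop}

\begin{proof}
Let $\eps=\eps(\kappa)$ and $\theta_\kappa=\max(\rho^{1/4},e^{-\sigma\eps/(4a)})$. Choose $N$ such that $2\rho^{N/4}\leq1$ and $P^N(x,A)\geq\theta_\kappa^N$ for all $x\in A$.

We first bound the volume of the neighbourhoods of $A$. Let $t'=te^{-LN}$. On $A^{(t')}$ we have $P^N1_{A^{(t)}}\geq\rho^{N/4}$. Since $A$ is compact and null, $m(A^{(t')})\leq\rho^{2N}$ for small $t$. Lemma \ref{small} then gives
\[
\rho^{N/4}\,m(A^{(t')})^{1/2}\leq2\rho^N\,m(A^{(t)})^{1/2},\qquad\text{hence}\qquad m(A^{(t')})\leq\rho^Nm(A^{(t)}).
\]
As $\rho^N=(e^{-LN})^\sigma$, it follows that $m(A^{(t)})=O(t^\sigma)$ as $t\to0$.

Suppose that $\bdim A>\kappa$. For arbitrarily small $r$, the set $A$ then contains a $2r$-separated subset with at least $r^{-\kappa}$ points. Apply Lemma \ref{smooth} to the uniform measure on this subset, with $K=(\supp\mu^N)A$, $E=A$ and $t=r^{\eps/2}$. For $n$ we take the least multiple of $N$ such that $n\geq a|\log r|$. We have $P^n_K(x,A)\geq\theta_\kappa^n$ for $x\in A$, so
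\[
\theta_\kappa^N\,r^{\sigma\eps/4}\leq\theta_\kappa^n\leq O(r^{\sigma\eps/2})+2r^{\eps/2}.
\]
This is false for small $r$.
\end{proof}

\section{Construction of an open trap}

\emph{From now on, $D$ is amenable.} This section is devoted to the following result.

\begin{prop}\label{open}
Let $\theta\in(0,1)$ and let $F\subseteq X$ be a discrete set. There is a non-empty open $\theta$-trap whose closure does not meet $F$.
\end{prop}

The \emph{strategy} is as follows. Lemma \ref{folner} gives a trap of positive volume, but it may have empty interior, and a given orbit may miss it. We thicken it into an open set $A$, at the price of a very small leak $W$. Few points send much mass to $W$; we call them bad. Consider a point of $A$ away from the bad points. If the walk from this point spreads out, it is smoothed, and it comes back to $A$ away from the bad points. If it does not spread out, then by symmetry it returns extremely close to its starting point with a large probability. This may be repeated an uncontrolled number of times, for instance near a finite orbit. The key observation is that the small displacements cannot add up.

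\subsection{Thickening}

Put $\alpha=\sigma/4$. This exponent does not depend on the integer $N$ below. The iteration in the proof is similar in spirit to the decoding of expander codes \cite{SS}.

\begin{lemma}\label{thick}
For every large enough $N$, there is a compact set $E_*$ with $m(E_*)>0$ and the following property. For every small enough $\delta>0$, there are an open set $A$ with $E_*\subseteq A\subseteq E_*^{(1)}$ and a compact set $W$ such that
\[
m(W^{(\delta)})\leq\delta^\alpha\qquad\text{and}\qquad P^N(x,A\cup W)\geq\tfrac18\quad\text{for all }x\in A^{(\delta)} .
\]
\end{lemma}

\begin{proof}
Assume that $24\rho^{N/2}\leq1$ and $e^{LN}\geq12$. Let $E_*$ be given by Lemma \ref{folner} for $\nu=m$. Choose $t\in(0,1]$ so that $V=E_*^{(t)}\setminus E_*$ has measure at most $\rho^{2N}$. Writing $y_+=\max(y,0)$, define
\[
\phi_0=\big(1-d(\cdot,E_*)/t\big)_+,\qquad\phi_{j+1}=\min\big(\phi_0,\ (12P^N\phi_j-3)_+\big).
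\]
By induction, the sequence $(\phi_j)$ is non-increasing, $\phi_j=1$ on $E_*$, and $\mathrm{Lip}(\phi_j)\leq t^{-1}e^{2LNj}$. The differences $w_j=\phi_j-\phi_{j+1}$ are non-negative, vanish outside $V$, and satisfy $w_{j+1}\leq12P^Nw_j$. Lemma \ref{small} gives $\|w_{j+1}\|_2\leq24\rho^N\|w_j\|_2$, whence $\|w_j\|_2^2\leq\rho^{Nj}$.

Take $j=\lfloor|\log\delta|/(3LN)\rfloor$, and set
\[
A=\{\phi_{j+1}>0\},\qquad W=\{w_j\geq\tfrac1{16}\}.
\]
The functions $w_j$ and $P^N\phi_j$ are $O(\delta^{-2/3})$-Lipschitz. For small $\delta$, they therefore vary by at most $\frac1{32}$ over a distance $\delta$. Hence $w_j\geq\frac1{32}$ on $W^{(\delta)}$, and $m(W^{(\delta)})\leq2^{10}\rho^{Nj}=O(\delta^{\sigma/3})$. This is at most $\delta^\alpha$ for small $\delta$.

Finally, $P^N\phi_j>\frac14$ on $A$, so $P^N\phi_j\geq\frac3{16}$ on $A^{(\delta)}$. The inequality $\phi_j\leq1_{A\cup W}+\frac1{16}$ concludes the proof.
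\end{proof}

\subsection{Choice of the parameters}

We may increase $\theta$, so we assume that $\theta\geq e^{-\tau/4}$. With the notation of Lemma \ref{smooth}, put
\[
\kappa=\frac{|\log\theta|}{6L},\qquad\eps=\min(\eps(\kappa),\eps(1)),\qquad b=\frac{\eps^2}{4aL}.
\]
Next, fix $N$ large enough for Lemma \ref{thick}, and such that
\[
\theta^N\leq\frac1{16},\qquad\frac{7aL\log8}{N}\leq\frac{b\alpha}4 .
\]
This determines $E_*$. We put $K=(\supp\mu^N)\,\overline{E_*^{(3)}}$.

The last parameter is an integer $p$. \emph{All the statements below hold for $p$ large enough in terms of the previous choices and of $F$.} We use four scales $r\leq\eta\leq\delta_1\leq\delta$ and an integer $k$:
\[
r=e^{-4Lp},\qquad\eta=e^{-\eps p},\qquad\delta_1=\eta^{1/(2aL)},\qquad\delta=\delta_1^{\eps/2}=e^{-bp},\qquad k=\Big\lceil\frac{7aLp}N\Big\rceil .
\]
The choice of $N$ ensures that
\begin{equation}\label{survival}
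8^{-k}\geq\tfrac18\,\delta^{\alpha/4}.
\end{equation}
Let $A$ and $W$ be given by Lemma \ref{thick} at the scale $\delta$.

\subsection{Bad points}

\begin{lemma}\label{bad}
For every $n\geq0$, the set $\cB_n=\{x\in K:P^n_K(x,W)>\delta^{\alpha/2}\}$ satisfies $m(\cB_n^{(\eta)})\leq\delta^{\alpha/2}$.
\end{lemma}

\begin{proof}
\emph{First case: $n\leq a|\log\delta_1|$.} Then $e^{Ln}\eta\leq\eta^{1/2}\leq\delta$, so $P^n(x,W^{(\delta)})>\delta^{\alpha/2}$ for all $x\in\cB_n^{(\eta)}$. The integral of $P^n(\cdot,W^{(\delta)})$ equals $m(W^{(\delta)})\leq\delta^\alpha$, and Markov's inequality applies.

\emph{Second case: $n>a|\log\delta_1|$.} Suppose that $\cB_n$ contains a $2\delta_1$-separated set with at least $1/\delta_1$ points. Apply Lemma \ref{smooth}, with exponent $1$ and at the scale $\delta_1$, to the uniform measure on this set. Taking $E=W$ and $t=\delta$, we get $\delta^{\alpha/2}\leq\delta^\alpha+2\delta$, which is false. Hence $\cB_n^{(\eta)}$ is covered by at most $1/\delta_1$ balls of radius $3\delta_1$. As $\dim G\geq3$, its measure is $O(\delta_1^2)$, which suffices.
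\end{proof}

We define the sets of bad and good points by
\[
\cB=(F\cap K)\cup\bigcup_{j=1}^k\cB_{jN},\qquad\cG=\{x\in A:d(x,\cB)>\eta/2\}.
\]
The finite set $F\cap K$ does not depend on $p$, so
\begin{equation}\label{badvol}
m(\cB^{(\eta)})\leq(k+1)\,\delta^{\alpha/2}.
\end{equation}
This tends to $0$ as $p\to\infty$, while $m(A)\geq m(E_*)$. Thus $\cG$ is a non-empty open set.

\subsection{Sticky points}

We say that $x\in X$ is \emph{sticky} if $P^{2p}(x,B(x,r))\geq\theta^{2p}$.

\begin{lemma}\label{nonsticky}
If $x\in A^{(\delta)}\setminus\cB$ is not sticky, then $P^{kN}(x,\cG)\geq\theta^{kN}$.
\end{lemma}

\begin{proof}
Let $u_j$ be the probability that the trajectory from $x$ lies in $A$ at the times $N,2N,\dots,jN$, with $u_0=1$. Such a trajectory stays in $K$ up to the time $(j+1)N$. By Lemma \ref{thick}, and because $x\notin\cB$, we have for $j<k$
\[
u_{j+1}\geq\tfrac18u_j-P_K^{(j+1)N}(x,W)\geq\tfrac18u_j-\delta^{\alpha/2}.
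\]
Therefore $P^{kN}_K(x,A)\geq u_k\geq8^{-k}-2\delta^{\alpha/2}$.

We now bound the mass that ends in $A\setminus\cG$. Let $g,g'$ be independent with law $\mu^p$. If $gx$ and $g'x$ lie in the same ball of radius $e^{-6Lp}$, then $d(g'^{-1}gx,x)<2e^{-5Lp}\leq r$. By symmetry, $g'^{-1}g$ has law $\mu^{2p}$. Since $x$ is not sticky, the measure $\nu=P^p(x,\cdot)$ thus gives mass at most $\theta^p=(e^{-6Lp})^\kappa$ to every such ball.

As $kN-p\geq6aLp$, we may apply Lemma \ref{smooth} to $\nu$ at the scale $e^{-6Lp}$, with $n=kN-p$, $E=A\setminus\cG$ and $t=\eta/2$. Using $E^{(t)}\subseteq\cB^{(\eta)}$ and \eqref{badvol}, we find
\[
P^{kN}_K(x,A\setminus\cG)\leq(k+1)\delta^{\alpha/2}+4e^{-6L\eps p}/\eta\leq(k+1)\delta^{\alpha/2}+4\delta .
\]
By \eqref{survival}, these error terms are negligible compared with $8^{-k}$. We conclude that $P^{kN}(x,\cG)\geq\frac128^{-k}\geq16^{-k}\geq\theta^{kN}$.
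\end{proof}

\begin{lemma}\label{chain}
Let $x_0,\dots,x_\ell$ be sticky points with $x_0\in A$ and $d(x_i,x_{i+1})<r$ for all $i<\ell$. Then $d(x_0,x_\ell)\leq e^{-3Lp}$, whatever the value of $\ell$.
\end{lemma}

\begin{proof}
Put $J=\lceil2\theta^{-2p}\rceil$. Then $J\leq3e^{\tau p/2}$, so $4Jr\leq e^{-3Lp}\leq r_Ke^{-2Lp}$. It is enough to prove that $d(x_0,x_\ell)<2Jr$.

Suppose that this fails. The chain then contains points $y_0,\dots,y_{J-1}$ with $2ir\leq d(x_0,y_i)<(2i+1)r$. Their mutual distances lie between $r$ and $4Jr$. Each of the sets
\[
H_i=\{g\in\Gamma:d(gy_i,y_i)<r\}
\]
has $\mu^{2p}$-measure at least $\theta^{2p}$. If $g\in H_i\cap H_j$ with $i\neq j$, then $gy_i\in K$ and $d(gy_i,gy_j)\leq3d(y_i,y_j)$. By \eqref{pair2}, $\mu^{2p}(H_i\cap H_j)\leq3C_0e^{-2\tau p}$. Consequently
\[
1\geq\mu^{2p}\Big(\bigcup_iH_i\Big)\geq J\theta^{2p}-3C_0J^2e^{-2\tau p}\geq2-27C_0e^{-\tau p},
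\]
which is false for large $p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{open}]
Consider the finite sequences $x_0,\dots,x_\ell$, with $\ell\geq0$, such that $x_0\in\cG$ and, for every $i<\ell$, the point $x_i$ is sticky and $d(x_i,x_{i+1})<r$. Let $\cS$ be the set of their endpoints. It is the union of $\cG$ and of the balls $B(x,r)$ centred at the sticky points $x\in\cS$. Thus $\cS$ is open and non-empty.

By Lemma \ref{chain}, every point of $\cS$ lies within distance $e^{-3Lp}+r\leq\eta/4$ of $\cG$. Hence $\overline\cS\subseteq A^{(\delta)}\setminus\cB$. In particular, $\overline\cS$ is contained in $K$ and does not meet $F$.

Let $x\in\cS$. If $x$ is sticky, then $P^{2p}(x,\cS)\geq\theta^{2p}$. Otherwise $P^{kN}(x,\cS)\geq\theta^{kN}$ by Lemma \ref{nonsticky}. Lemma \ref{basic}(1) shows that $\cS$ is a $\theta$-trap.
\end{proof}

\section{Confinement and ergodicity}

We spread the open trap over $X$ by means of $\Gamma$ and $D$. The points lying above finitely many finite orbits require a separate argument.

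\begin{proof}[Proof of Theorem \ref{conf}]
By Lemma \ref{basic}(2), it is enough to show that every point has a neighbourhood contained in a $\theta$-trap. Fix $\theta'\in(\theta,1)$ and a non-empty open $\theta'$-trap $\cS$. The set $Y=X_0\setminus\Gamma\pi(\cS)$ is invariant and not dense, so it is finite by the theorem of Benoist--Quint. A compact subset of $X\setminus\pi^{-1}(Y)$ is covered by finitely many sets $g^{-1}\cS u$ with $g\in\Gamma$ and $u\in D$. It is therefore contained in a $\theta'$-trap.

Now let $y\in\pi^{-1}(Y)$, and let $O$ be the finite orbit of $\pi(y)$. Choose $N$ with $\theta^N\leq\frac13$. Apply Lemma \ref{folner} to the uniform measure on $O$, and intersect the resulting set with $\pi^{-1}(O)$. We obtain a non-empty finite set $S\subseteq\pi^{-1}(O)$ such that $P^N(z,S)\geq\theta^N$ for all $z\in S$.

For small $t>0$, the compact set $\{x:te^{-LN}\leq d(x,S)\leq t\}$ does not meet $\pi^{-1}(Y)$, so it lies in a $\theta'$-trap $A$. If $d(x,S)<te^{-LN}$, then $P^N(x,S^{(t)})\geq\theta^N$. By Lemma \ref{basic}(1), $S^{(t)}\cup A$ is a $\theta$-trap. Finally, $y\in g^{-1}Su$ for some $g\in\Gamma$ and $u\in D$, and Lemma \ref{basic}(2) concludes.
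\end{proof}

\begin{prop}\label{erg}
The action of $\Gamma$ on $(X,m)$ is ergodic.
\end{prop}

\begin{proof}
By Theorem \ref{conf}, there are a compact set $A$ with $m(A)>0$ and an integer $N$ such that $P^N(x,A)\geq2\rho^N$ on $A$. Let $Z$ be an invariant Borel set with $m(A\cap Z)>0$. Lemma \ref{small}, applied with $V=A\cap Z$ and $f=1_V$, gives $m(A\cap Z)\geq\rho^{2N}$. Choose such a set $Z$ for which $m(A\cap Z)$ is less than twice the infimum of these values, and replace $Z$ by $\Gamma(A\cap Z)$. If $Z$ is split into two invariant Borel sets, one of them meets $A$ in a null set, and is then null. Thus $\Gamma$ acts ergodically on $Z$.

Each translate $Zu$, with $u\in D$, is consequently equal to $Z$ or disjoint from $Z$, up to a null set. After discarding a null set invariant under $\Gamma$ and $D$, we may assume that this holds exactly. Let $D'$ be the stabilizer of $Z$ in $D$, and write $X/D'=G/\Lambda'$. The image $Z'$ of $Z$ in $G/\Lambda'$ projects injectively to $X_0$, so its measure is finite and positive. The vector $1_{Z'}\in L^2(G/\Lambda')$ is fixed by the unbounded group $\Gamma$. By the Howe--Moore theorem \cite[\S2.2]{Zim}, it is fixed by $G$. Hence $Z'$ is conull, and so is $Z$.
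\end{proof}

\section{Conclusion}

We now prove Theorem \ref{main}. Together with Proposition \ref{converse}, it yields Theorem A. For both (a) and (b), we first obtain positive dimension and then apply Proposition \ref{dimgap}. In this section, $\kappa=\tau/(7L)$.

\subsection{Closed invariant sets}

\begin{lemma}\label{dimset}
A closed $\Gamma$-invariant set $F$ with an accumulation point contains a compact set of upper box dimension at least $\tau/(6L)$.
\end{lemma}

\begin{proof}
Let $z$ be an accumulation point of $F$. Let $A$ be a compact $e^{-\tau/2}$-trap containing $z$, and put $K=\overline{A^{(2)}}$. Choose $z'\in F$ at a small distance $t>0$ from $z$. Let $n$ be the largest integer such that $t\leq r_Ke^{-2Ln}$. Put $r=te^{-Ln}$, which is comparable to $e^{-3Ln}$.

Consider a partition of $F\cap K$ into $M$ sets of diameter at most $r$, and let $g,g'$ be independent with law $\mu^n$. With probability at least $ce^{-\tau n/2}$ we have $gz\in A$, and then $gz$ and $gz'$ both lie in $F\cap K$. By the Cauchy--Schwarz inequality, the pairs $(gz,gz')$ and $(g'z,g'z')$ fall in the same pair of pieces with probability at least $c^2e^{-\tau n}/M^2$.

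On this event, $h=g'^{-1}g$ moves each of $z$ and $z'$ by at most $t$. Hence $hz\in K$ and $d(hz,hz')\leq3t$. As $h$ has law $\mu^{2n}$, inequality \eqref{pair2} gives
\[
c^2e^{-\tau n}/M^2\leq3C_0e^{-2\tau n}.
\]
So $M\geq c'r^{-\tau/(6L)}$, with $c'>0$ independent of $z'$. It remains to let $z'$ tend to $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $F$ be closed, invariant and not discrete, and fix $\theta\in(\theta_\kappa,1)$. By Theorem \ref{conf}, the compact set given by Lemma \ref{dimset} lies in a compact $\theta$-trap $A$. Then $F\cap A$ is a compact $\theta$-trap of upper box dimension greater than $\kappa$. By Proposition \ref{dimgap}, $m(F)>0$. By Proposition \ref{erg}, $F$ is conull. Being closed, it equals $X$.
\end{proof}

\subsection{Invariant Radon measures}

\begin{lemma}\label{dimmeas}
Let $\nu$ be an atom-free $\Gamma$-invariant Radon measure. Every compact set $E$ with $\nu(E)>0$ satisfies $\bdim E\geq\tau/(4L)$.
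\end{lemma}

\begin{proof}
Let $K$ be a compact $e^{-\tau/2}$-trap containing $E$. For small $t>0$, let $n$ be the largest integer such that $t\leq r_Ke^{-2Ln}$, and put
\begin{align*}
R_t&=\{(x,y):x\in K,\ t/2<d(x,y)\leq t\},\\
R'_t&=\{(x,y):x\in K,\ t\leq d(x,y)\leq te^{Ln}\}.
\end{align*}
Let $g$, of law $\mu^n$, act diagonally. By \eqref{pair2}, it sends a given point of $R_t$ into $R'_t$ with probability at least $ce^{-\tau n/2}-3C_0e^{-\tau n}$. By \eqref{pair2} again, it sends a given point of $R'_t$ into $R_t$ with probability at most $3C_0e^{-\tau n}$. Since $\nu\otimes\nu$ is invariant and $\mu$ is symmetric, the masses exchanged in the two directions are equal. Therefore
\[
\big(ce^{-\tau n/2}-3C_0e^{-\tau n}\big)\,(\nu\otimes\nu)(R_t)\leq3C_0e^{-\tau n}\,\nu(K^{(2)})^2,
\]
and $(\nu\otimes\nu)(R_t)=O(e^{-\tau n/2})=O(t^{\tau/(4L)})$. The diagonal is null because $\nu$ has no atom. Summing over the scales $2^{-i}t$, we get
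\[
(\nu\otimes\nu)\{(x,y):x\in K,\ d(x,y)\leq t\}=O(t^{\tau/(4L)}).
\]
If $E$ is partitioned into $M$ Borel sets of diameter at most $t$, the left-hand side is at least $\nu(E)^2/M$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $\nu$ be an atom-free invariant Radon measure. Its absolutely continuous and singular parts with respect to $m$ are invariant. The first is a multiple of $m$ by Proposition \ref{erg}. So we suppose that $\nu$ is singular and non-zero, and seek a contradiction.

Fix $\theta\in(\theta_\kappa,1)$. By Theorem \ref{conf}, there are a compact set $A$ with $\nu(A)>0$ and an integer $N$ such that $P^N(x,A)\geq3\theta^N$ on $A$. Choose a compact set $E\subseteq A$ with $m(E)=0$ and $2\nu(A\setminus E)<\theta^N\nu(A)$. In the notation of Lemma \ref{core},
\[
\cE(E)\geq\cE(A)-2\nu(A\setminus E)>2\theta^N\nu(E).
\]
By Lemmas \ref{core} and \ref{basic}(1), $E$ contains a compact $\theta$-trap $E_*$ with $\nu(E_*)>0$. Proposition \ref{dimgap} gives $\bdim E_*\leq\kappa$, which contradicts Lemma \ref{dimmeas}.

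Finally, an ergodic invariant measure with an atom is a multiple of the counting measure of an orbit. If the measure is Radon, this orbit is discrete.
\end{proof}

\subsection{Orbits}

\begin{proof}[Proof of Theorem \ref{main}(c) and (d)]
By (a), the orbit $\Gamma x$ is dense or discrete. Let $\theta\in(0,1)$.

Suppose that $\Gamma x$ is dense, and let $U$ be a non-empty open set. By (a), $X\setminus\Gamma U$ is discrete. Proposition \ref{open} gives a non-empty open $\theta$-trap $\cS$ with $\overline\cS\subseteq\Gamma U$. By compactness, and since $\mu(\id)>0$, we have $\inf_{y\in\cS}P^\ell(y,U)>0$ for large $\ell$. We also have $P^\ell(x,\cS)>0$ for large $\ell$. Hence $\liminf_nP^n(x,U)^{1/n}\geq\theta$, and $\theta$ is arbitrary.

Suppose that $\Gamma x$ is discrete. Intersecting it with a compact $\theta$-trap that contains $x$, we obtain a non-empty finite $\theta$-trap $S$. Then $\langle P^n1_S,1_S\rangle\geq c\theta^n$ in $\ell^2(\Gamma x)$. As $\theta$ is arbitrary, $P$ has norm $1$ on $\ell^2(\Gamma x)$. By Kesten's criterion, $\Gamma x$ carries an invariant mean.

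In that case $\Gamma\pi(x)$ carries an invariant mean too. If $\Lambda_0$ is arithmetic, it is finite by Lemma \ref{arith} below. Conversely, the preimage of a finite subset of $X_0$ is discrete.
\end{proof}

\appendix

\section{Amenable orbits in the arithmetic case}

\begin{lemma}\label{arith}
Let $\Lambda_0\subseteq G$ be an arithmetic lattice and $\Gamma\subseteq G$ a finitely generated Zariski dense subgroup. Every $\Gamma$-orbit in $G/\Lambda_0$ that carries an invariant mean is finite.
\end{lemma}

\begin{proof}
The centre of $G$ is finite, so we may replace all the groups by their adjoint images. Conjugating $\Gamma$, we may assume that the orbit is that of the base point. Let $\mathbb K=\C$ if $\g$ has a complex structure, and $\mathbb K=\R$ otherwise. By arithmeticity, there are a number field $k\subseteq\mathbb K$ and an absolutely simple $k$-form $\mathfrak h$ of the $\mathbb K$-Lie algebra $\g$ such that $\Lambda_0$ is commensurable with $\mathbf H(\mathcal O_k)$ \cite[\S5.5]{Mor}. Here $\mathbf H=\mathrm{Aut}(\mathfrak h)^\circ$ is viewed as a subgroup of $SL_n$ by means of a basis of $\mathfrak h$.

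The group $\Delta=\Gamma\cap\Lambda_0\cap\mathbf H(\mathcal O_k)$ has finite index in $\Gamma\cap\Lambda_0$, so $\Gamma/\Delta$ carries an invariant mean. Averaging against this mean gives the following property.
\begin{itemize}
\item[$(\ast)$] If $\Gamma$ acts continuously on a compact space and $\Delta$ preserves a probability measure, then $\Gamma$ preserves a probability measure.
\end{itemize}
By Furstenberg's lemma \cite[\S3.2]{Zim}, a strongly irreducible subgroup of a special linear group over a local field is bounded as soon as it preserves a probability measure on the projective space. Projecting onto each non-trivial irreducible summand, we deduce a second property.
\begin{itemize}
\item[$(\ast\ast)$] If $V$ is a finite-dimensional algebraic representation of $G$, every finite $\Gamma$-invariant measure on $\PP(V)$ is carried by $\PP(V^G)$.
\end{itemize}

We first show that $\Gamma\subseteq\mathbf H(k)$. Let $\iota$ be a field automorphism of $\C$ fixing $k$. Let $\Gamma$ act on $\PP(M_n(\C))$ by $\gamma\cdot[M]=[\gamma M\iota(\gamma)^{-1}]$. The group $\Delta$ fixes the class of the identity, so $(\ast)$ provides an invariant probability measure $\xi$. The map sending $M$ to its image in $\C^n$ is equivariant, and $G$ acts irreducibly on $\C^n$. By $(\ast\ast)$, applied to the exterior powers of $\C^n$, the measure $\xi$ is carried by invertible matrices.

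The image of $\xi\otimes\xi$ under $(M,M')\mapsto[M'M^{-1}]$ is invariant under conjugation by $\Gamma$. By $(\ast\ast)$ and Schur's lemma, it is carried by the class of the identity. Thus $\xi$ is a Dirac mass at some $[M_0]$. The group $\Delta$ fixes $[M_0]$ under conjugation. If $M_0$ had a non-zero traceless part, $(\ast)$ and $(\ast\ast)$ would give a contradiction in the space of traceless matrices. So $M_0$ is scalar. For $\gamma\in\Gamma$, the matrix $\gamma\,\iota(\gamma)^{-1}$ is then a scalar automorphism of a simple Lie algebra, hence the identity. As $\iota$ is arbitrary, $\gamma$ has entries in $k$.

Let $v$ be a finite place of $k$. The group $\Delta\subseteq SL_n(\mathcal O_v)$ preserves a probability measure on $\PP(k_v^n)$, hence so does $\Gamma$. Being Zariski dense in $\mathbf H$, the group $\Gamma$ is strongly irreducible over $k_v$. It is therefore bounded in $SL_n(k_v)$, and $\Gamma\cap SL_n(\mathcal O_v)$ has finite index in $\Gamma$. Since $\Gamma$ is finitely generated, this index is $1$ for all but finitely many $v$. So $\Gamma\cap\mathbf H(\mathcal O_k)$ has finite index in $\Gamma$, and the same holds for $\Gamma\cap\Lambda_0$.
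\end{proof}

\end{document}
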